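# Explicit tree codes approaching the Blokh–Zyablov and Singleton bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dittmer and Ostrovsky, and independently Wang, recently constructed explicit tree codes with small constant rate and distance. We construct explicit infinite linear tree codes with the rate–distance tradeoffs of classical block codes. Over every fixed finite field, with symbols of constant size, our codes approach the Blokh–Zyablov bound. With $O(\log t)$-bit symbols at time $t$, they approach the Singleton bound. All the codes are decodable in deterministic polynomial time up to half their designed distance. As an application, we obtain deterministic polynomial-time interactive coding with constant rate and error tolerance $1/4-\varepsilon$.

## 1. Introduction

### 1.1 Definitions

Times are $0,1,2,\dots$, intervals consist of integers, and $\log=\log_2$. For a function $c$ and a set $I$, write $c(I)=\sum_{t\in I}c(t)$.

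A *linear tree code* is an $\mathbb F_q$-linear map $C$ on streams such that $C(x)_t$ depends only on $x_0,\dots,x_t$. Its *rate* is the ratio of the input symbol length to the output symbol length. It is *explicit* if its first $T$ outputs are computable deterministically in time polynomial in $T$.

Each output symbol $y$ is divided into equal *coordinates*, and $\|y\|$ is the fraction of them that are nonzero. We use two metrics.

- In the *symbol metric*, the whole symbol is one coordinate. This is the usual metric for tree codes.
- In the *$\mathbb F_q$-metric*, each field element is a coordinate. Guarantees in this metric imply the same guarantees in the symbol metric.

The code has *distance* $\delta$ if, whenever the first nonzero symbol of $x$ is $x_a$,
$$\sum_{t\in[a,T)}\|C(x)_t\|\ge\delta(T-a)\qquad\text{for all }T>a.$$

A received coordinate has *cost* $0$ if it is correct, $1$ if it is erased, and $2$ if it is wrong. Let $c(t)$ be the average cost of the coordinates at time $t$. A function $c$ on $[0,T)$ is *$\delta$-sparse* if
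$$c([a,T))\le\delta(T-a)\qquad\text{for all }0\le a<T.$$

The code is **$\delta$-decodable** if a deterministic polynomial-time algorithm recovers $x_0,\dots,x_{T-1}$ from every received prefix of length $T$ whose cost is $\delta$-sparse. Such a code has distance $\delta$ (Lemma 5). It also has *decoding radius* $\delta/2$: it corrects any error pattern that occupies at most a $\delta/2$ fraction of every suffix. This suffix condition is the standard one [FGOS15, BE17, Wan26].

### 1.2 Previous work

Schulman [Sch96] proved that tree codes with constant rate, distance and alphabet size exist. For three decades, polynomial-time constructions had vanishing rate or vanishing distance; see [GHKRW16, CHS18, BCY22, Yan25]. Two recent papers removed this loss.

- Dittmer and Ostrovsky [DO26] give an explicit binary-input code with constant rate and distance and a very fast online encoder. The distance they prove is at most $1/96$, with output symbols of more than $600$ bits.
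- Wang [Wan26] gives a linear binary-input code with $528$-bit output symbols. Its proved distance and decoding radius are $1/6144$, and encoding and decoding take $\widetilde O(T)$ time. With $O(\log^2T)$-bit symbols, Wang obtains rate $1/3$ and radius $1/12$.

These are the best results we know. Neither paper optimizes constants, but both methods lose constant factors at several steps. Their analyses use only a fixed fraction of the check symbols, and they add separate encodings for short windows and for unbounded depth.

The Singleton bound for tree codes is asymptotically $\delta\le1-R$. Earlier explicit codes attaining it have symbols whose bit length is polynomial in the depth; see [Pud16] and the accounts of Yankovitz's MDS tree codes in [DO26, Wan26].

### 1.3 Results

Let $H_q$ be the $q$-ary entropy function on $[0,1-1/q]$. The Blokh–Zyablov bound [BZ82] is the rate achieved for *block* codes by multilevel concatenation:
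$$R_q(\delta)=\int_0^{1-H_q(\delta)}\left(1-\frac{\delta}{H_q^{-1}(1-x)}\right)dx .$$

**Theorem 1 (Blokh–Zyablov bound).** Fix a prime power $q$, a distance $0<\delta<1-1/q$, and $0<R<R_q(\delta)$. There are constants $k,m$ with $k/m\ge R$ and an explicit linear tree code $(\mathbb F_q^k)^{\mathbb N}\to(\mathbb F_q^m)^{\mathbb N}$ that is $\delta$-decodable in the $\mathbb F_q$-metric.

For $q=2$, this gives positive rate at every bitwise distance below $1/2$, and rate $1-O(\delta\log^2(1/\delta))$ for small $\delta$. Taking $q$ large gives, for every $\delta\in(0,1)$, constant-alphabet codes with rates approaching
$$1-\delta-\delta\ln(1/\delta).$$
For example, radius $1/6144$ is attained at rate $0.997$.

The next theorem is in exactly the model of [DO26, Wan26], with one input bit per step.

**Theorem 2 (binary input).** Let $n\ge2$ and $m>n+2$ be integers, and let
$$0<\delta<\Bigl(1-\frac1n\Bigr)\Bigl(1-\frac{n+2}m\Bigr).$$
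There is an explicit linear tree code $\mathbb F_2^{\mathbb N}\to(\mathbb F_2^m)^{\mathbb N}$ that is $\delta$-decodable in the symbol metric.

With $528$-bit symbols and $n=23$, this gives distance $0.91$ and radius $0.455$. Eight-bit symbols give any distance below $1/4$.

**Theorem 3 (Singleton bound).** Fix $q$, a rational $R\in(0,1)$, and $0<\delta<1-R$. There is an explicit infinite linear tree code whose $t$-th output symbol has $m_t=O(\log(t+2))$ field elements, whose $t$-th input symbol has $Rm_t$ field elements, and which is $\delta$-decodable in the symbol metric.

**Theorem 4 (interactive coding).** Fix $0<\varepsilon<1/4$. Every alternating two-party protocol of $n$ bits can be simulated with $O_\varepsilon(n)$ symbols from an alphabet of size $O_\varepsilon(1)$, tolerating adversarial corruption of a $1/4-\varepsilon$ fraction of the symbols. Both parties are deterministic and run in polynomial time, given oracle access to their next-bit functions.

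The threshold $1/4$ is optimal for a fixed speaking order. It was reached without computational efficiency by Braverman and Rao [BR14], and with efficient randomized algorithms by Ghaffari and Haeupler [GH14].

**Limitations.** Our constants, including the exponents in the running times, depend on the fixed parameters and are large. The algorithms of [DO26, Wan26] are much faster. We do not reach the Singleton bound over a constant alphabet.

### 1.4 Ideas and credit

As in [DO26, Wan26], and earlier in [Yan25], our checks are sums of shifted input vectors. We follow [DO26] in tracking which inputs attain the smallest shifted position. We follow [Wan26] in decoding one coefficient at a time.

The main new ingredient is a shift pattern for which almost every check is useful and almost no input is counted twice (Section 3). Combined with algebraic-geometry codes, it gives Theorem 3.

The resulting symbols are short enough to concatenate with a convolutional inner code of logarithmic memory, which can be found greedily. This inner code also protects short windows at no extra cost in rate. Convolutional inner codes were studied in [JTZ88], and multilevel concatenation is due to [BZ82]. To decode, we prove a trellis version of Forney's generalized minimum distance decoding [For66].

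All hypotheses on $\delta$ are strict inequalities, so we assume throughout that $\delta$ is rational.

## 2. Preliminaries

If one received word has costs $c$ and $c'$ relative to $C(x)$ and $C(x')$, then
$$\|C(x-x')_t\|\le\tfrac12\bigl(c(t)+c'(t)\bigr).\tag{1}$$
Indeed, a coordinate where the codewords differ is either erased or wrong for at least one of them.

**Lemma 5.** A $\delta$-decodable code has distance $\delta$.

*Proof.* Let $x_a$ be the first nonzero symbol of $x$, and put $c(t)=\|C(x)_t\|$. Suppose $c([a,T))\le\delta(T-a)$, with $T>a$ minimal. Then $c([a,s))>\delta(s-a)$ for $a<s<T$, so $c$ is $\delta$-sparse on $[0,T)$. Erase the nonzero coordinates of $C(x)$. The decoder must return both $x$ and $0$ on $[0,T)$, a contradiction. ∎

We use one standard result on algebraic-geometry codes.

**Fact 6.** Fix a prime power $p\ge7$, and let $n_i=p^i(p-1)$ for $i\ge1$. For $1\le\kappa\le N\le n_i$, there is an $\mathbb F_{p^2}$-linear code of length $N$ and dimension $\kappa$ that corrects $e$ errors and $f$ erasures whenever $2e+f\le N-\kappa-2p^i$. Construction and decoding take deterministic time polynomial in $n_i$.

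These are subcodes of one-point codes on the $i$-th curve of the Garcia–Stichtenoth tower [GS96]. That curve has more than $n_i$ rational points and genus $g\le p^i$. The codes are constructed in [SAKSD01] and have designed distance $d^*=N-\kappa-g+1$. The basic decoding algorithm [SV90], applied after puncturing the erasures, works when $2e+f\le d^*-1-g$.

**Lemma 7.** Fix $q$, a rational $R_0\in(0,1)$, an integer $K\ge1$, and $\gamma>0$. There are $\mathbb F_q$-spaces $V,V'$ with $\dim V/(\dim V+\dim V')=R_0$ and, for every positive multiple $h$ of $K$, a linear map
$$P^{(h)}:V^h\to (V')^{h/K}$$
with the following property. A vector $\xi$ can be recovered from a corrupted copy of $(\xi,P^{(h)}\xi)$ whenever the total symbol costs $c_1,c_2$ of the two parts satisfy
$$R_0c_1+(1-R_0)c_2\le(1-R_0-\gamma)\,h/K.$$
Construction and decoding take time polynomial in $h$.

*Proof.* Write $R_0=k_0/m_0$. Choose a power $p\ge7$ of $q$ with $4K/(p-1)\le\gamma$. Put
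$$N_0=k_0h+(m_0-k_0)h/K\le m_0h.$$
Take the least $i\ge1$ with $n_i\ge N_0$, and put $v=\lfloor n_i/N_0\rfloor$. Then $1\le v\le p^2$ and $n_i\le2vN_0$. Hence $2p^i\le\gamma vm_0h/K$.

Apply Fact 6 with length $vN_0$ and dimension $vk_0h$. This code corrects total cost up to $vm_0(1-R_0-\gamma)h/K$. Put it in systematic form. Group the information positions into $h$ symbols of length $vk_0$, and the other positions into $h/K$ symbols of length $v(m_0-k_0)$. The cost over $\mathbb F_{p^2}$ is at most $vm_0(R_0c_1+(1-R_0)c_2)$, so decoding succeeds.

Finally, interleave $(p^2)!/v$ copies. This makes the symbol spaces independent of $h$. ∎

## 3. The shift pattern

### 3.1 Tiles, marks and shifts

For a power of two $h$, the $i$-th *$h$-block* is $[ih,(i+1)h)$, where $i\ge0$. A *tile of side $h$* is a product $A\times B$ of the $i$-th and $i'$-th $h$-blocks, where either $i'=i+2$, or $i$ is even and $i'=i+3$. We need three facts.

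**(T1)** The tiles partition $\{(j,t):0\le j\le t-2\}$. On a tile of side $h$, we have $h<t-j<4h$.

Indeed, $(j,t)$ lies in a tile of side $h$ exactly when $h$ is the largest power of two with $\lfloor t/h\rfloor-\lfloor j/h\rfloor\ge2$.

**(T2)** For given $t$ and $h$, at most $8$ tiles of side $h$ satisfy $\min A\le t\le\max B$.

**(T3)** If $0\le t-j<h$ and $j\ge4h$, some tile of side $h$ or $2h$ lies in $(j-4h,j)\times(t,t+4h)$.

To see this, suppose first that $j,t$ lie in one $2h$-block, and take its two neighbours. Otherwise they lie in $h$-blocks $i$ and $i+1$ with $i$ odd, and we take the $h$-blocks $i-1$ and $i+2$.

Fix a power of two $K$. A tile is *large* if its side is $h\ge K^2$. In a large tile $A\times B$:

- split $A$ into $K^2$ *column cells* of length $h/K^2$;
- split $B$ into $K$ *row cells* of length $h/K$;
- call $(a,b)$ a *mark* if $a$ begins a column cell and $b$ begins a row cell.

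Each large tile contains exactly $K^3$ marks. Let $\mu(X)$ be the number of marks in a set $X$. For $j\le t$, define the **shift**
$$w(t,j)=\mu\bigl([1,j]\times(t,\infty)\bigr).$$
A mark counted here has $1\le a\le t$, and $a$ is a multiple of $h/K^2$. Thus $K^2\le h\le K^2t$, and (T2) gives
$$w(t,j)\le W_t:=8K^3\bigl(1+\lfloor\log(t+1)\rfloor\bigr).\tag{2}$$
For $j\le j'\le t\le t'$, the definition gives
$$\bigl[w(t,j')-w(t,j)\bigr]-\bigl[w(t',j')-w(t',j)\bigr]=\mu\bigl((j,j']\times(t,t']\bigr).\tag{3}$$

### 3.2 The covering lemma

Given $r:[0,T)\to\mathbb Z_{\ge0}\cup\{\infty\}$, put
$$e_t(j)=r(j)+w(t,j)\qquad(j\le t).$$
When $\min_je_t(j)$ is finite, let $M_t$ be the set of minimizers. In the decoder, $r(j)$ will be the first unknown coefficient of input $j$.

**Lemma 8.** For every rational $\gamma\in(0,1/8)$ there are constants $K,D\ge1$ and $\zeta>0$ with the following property. Suppose $r$ is finite somewhere, but infinite at the last $D$ positions of $[0,T)$. Then there are $u>0$, a family of pairwise disjoint intervals $J$, and an interval $U_J$ for each $J$, such that:

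1. Each $J$ is a row cell of a large tile $A\times B$. For all $t\in J$, the set $M_t$ is one fixed set $M_J\subseteq U_J\subseteq A$.
2. $J$ and $U_J$ lie in $[T-(1+\gamma)u,T)$, and $|J|\ge\zeta u$.
3. $\sum_J|J|\ge(1-4\gamma)u$.
4. The sets $U_J$ can be made pairwise disjoint by at most $\gamma u$ deletions of points in total.

These objects are computable from $r$ in polynomial time.

*Proof.* Choose an integer $\alpha$, and then a rational $0<\eta<\gamma/8$, so that
$$(\alpha-8)\log(1+\gamma)\ge8\log(8/\gamma),\qquad \log_4\frac{\gamma}{8\eta}-1>\alpha\log(1/\gamma).$$
Both depend only on $\gamma$. We choose $K\ge1/\gamma$ in Step 3, and then take $D\ge4K^2/\eta$.

Put $\tilde r(j)=r(j)+w(T,j)$, so that
$$e_t(j)=\tilde r(j)+\mu\bigl([1,j]\times(t,T]\bigr).$$
Let $j_0$ minimize $\tilde r(j)-\alpha K^3\log(T-j)$, and put $u=T-j_0>D$. For every $j$,
$$\tilde r(j)-\tilde r(j_0)\ge\alpha K^3\log\frac{T-j}{u}.\tag{4}$$
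Let $I$ be the set of integers in $[j_0+\gamma u,\;T-\gamma u]$. Then $|I|\ge(1-3\gamma)u$, and $M_t$ is defined for every $t\in I$.

**Step 1: the minimizers lie in a bounded range of scales.** We claim that
$$j_0-\gamma u\le j\le t-\eta u\qquad\text{for }t\in I,\ j\in M_t.\tag{5}$$

Suppose $j<j_0-\gamma u$, and put $\lambda=(T-j)/u>1+\gamma$. By (T1), every mark in $(j,j_0]\times(t,T]$ belongs to a tile with side between $\gamma u/4$ and $\lambda u$. By (T2), there are at most $8K^3\log(8\lambda/\gamma)$ such marks. So (4) gives
$$e_t(j)-e_t(j_0)\ge K^3\bigl(\alpha\log\lambda-8\log(8\lambda/\gamma)\bigr)>0.$$

Suppose instead that $t-\eta u<j\le t$. Then $j-j_0\ge\gamma u/2$. Apply (T3) for every power of four $h$ in $[\eta u,\gamma u/8]$. This gives at least $\log_4(\gamma/(8\eta))-1$ distinct large tiles inside $(j_0,j]\times(t,T]$. Since $T-j\ge\gamma u$, (4) gives
$$e_t(j)-e_t(j_0)\ge K^3\Bigl(\log_4\frac\gamma{8\eta}-1-\alpha\log\frac1\gamma\Bigr)>0.$$
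This proves (5).

**Step 2: the minimizers move forward.** Put $g(t)=\max M_t$. By (3), if $j<g(t)$ and $t'>t$, then $e_{t'}(g(t))\le e_{t'}(j)$. Hence $g$ is nondecreasing on $I$. The inequality is strict if there is a mark in $(j,g(t)]\times(t,t']$. Therefore:

> $(*)$ If $(a,b)$ is a mark with $a\le g(t)$ and $t<b$, then $M_{t'}\subseteq[a,\infty)$ for all $t'\in[b,T)$.

**Step 3: choosing the cells.** Assign each $t\in I$ to the tile containing $(g(t),t)$. By (5) and (T1), its side satisfies $\eta u/4<h<2u$, so the tile is large. There are at most $\log(16/\eta)$ such sides. For each side, at most $2(4/\eta+2)$ tiles have $B\cap I\ne\emptyset$. So the number of tiles used is at most a constant $Z\ge1$ that does not depend on $K$. Choose $K\ge4Z/\gamma$.

In each tile used, consider the first and last row cells containing a time assigned to that tile. Select all row cells strictly between them. Since $g$ is nondecreasing, every time in a selected cell is assigned to that tile. The selected cells are therefore pairwise disjoint.

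At most $Z\cdot2\cdot2u/K\le\gamma u$ times of $I$ remain uncovered. This proves item 3. Also $|J|\ge\zeta u$ with $\zeta=\eta/(4K)$.

**Step 4: the minimizers are fixed on each cell.** Let $J$ be selected in $A\times B$. Some time before $J$ is assigned to this tile. Apply $(*)$ to that time and the mark $(\min A,\min J)$. For $t\in J$ we get $\min M_t\ge\min A$. Since $g(t)\in A$, we have $M_t\subseteq A$.

There are no marks in $A\times(\min J,\max J]$. By (3), the minimizers of $e_t$ within $A$ are therefore the same for all $t\in J$. Call this set $M_J$, and put $U_J=[\min M_J,\max M_J]$. This proves item 1, and (5) gives item 2.

**Step 5: the overlaps are small.** Let $a_J$ begin the column cell containing $\max M_J$. Since $J$ is not the last row cell of its tile, $(a_J,\max J+1)$ is a mark. By $(*)$, every later selected cell $J'$ has $U_{J'}\subseteq[a_J,\infty)$.

The sets $U_J\cap[0,a_J)$ are thus pairwise disjoint. Each omits at most $h/K^2=|J|/K$ points of $U_J$. The total is at most $u/K\le\gamma u$, which proves item 4.

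Every step is constructive. To find $j_0$, compare the rational numbers $2^{\tilde r(j)}/(T-j)^{\alpha K^3}$; values of $\tilde r$ more than $\alpha K^3\log T$ above the minimum can be ignored. ∎

## 4. The outer code

**Proposition 9.** Fix $q$, integers $0<k<n$, and a rational $0<\rho<1-k/n$. For all sufficiently large constants $D,L_0$ and every integer constant $L\ge1$, put
$$\ell_t=L_0\bigl(L+\lfloor\log(t+1)\rfloor\bigr).$$
There is an explicit linear tree code with inputs $x_t\in\mathbb F_q^{k\ell_t}$ and outputs $(x_t,\chi_t)\in\mathbb F_q^{n\ell_t}$ such that:

- $\chi_t$ depends only on inputs before time $t$;
- a deterministic polynomial-time algorithm recovers $x_0,\dots,x_{T-1}$ whenever the symbol cost is $\rho$-sparse on $[0,T)$ and zero at the last $\min(D,T)$ positions.

*Proof.* Choose rationals $R_0$ and $\gamma\in(0,1/8)$ with $k/n<R_0<1-\rho$ and
$$\frac{\rho+3\gamma}{1-4\gamma}+2\gamma\le1-R_0-\gamma.\tag{6}$$
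Take $K,D,\zeta$ from Lemma 8, and $V,V',P^{(h)}$ from Lemma 7. Increasing $D$ only weakens the claim.

**Encoding.** For each large tile $A\times B$ of side $h$ and each row cell $J\subseteq B$, regard $P^{(h)}$ as a map $V^A\to(V')^J$. Denote its blocks by $P_{t,j}:V\to V'$, for $t\in J$ and $j\in A$. Set $P_{t,j}=0$ when $(j,t)$ is in no large tile.

After padding with zeros, regard $x_j$ as a polynomial $x_j(z)$ with coefficients in $V$ and degree less than $d_j=\lceil k\ell_j/\dim V\rceil$. Define
$$\chi_t(z)=\sum_{j<t}z^{w(t,j)}P_{t,j}\,x_j(z),$$
where $P_{t,j}$ acts on each coefficient.

By (2), $\chi_t$ occupies at most $(d_t+W_t)\dim V'$ field elements. We have $k\dim V'/\dim V<n-k$ and $1+W_t\le9K^3\ell_t/L_0$. So $\chi_t$ fits in $(n-k)\ell_t$ elements once $L_0$ is large, whatever the value of $L$.

**Advice.** We first give the decoder some advice that depends only on the cost function $c$. Put $S(v)=c([T-v,T))$ and $\beta=\gamma\zeta/12$. For each $v_i=\lceil(1+\beta)^i\rceil\le T$, with $i\ge0$, the advice contains $\lfloor S(v_i)/(\beta v_i)\rfloor$. This takes $O(\log T)$ bits in total.

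Since $0\le c\le2$, the advice determines every $S(v)$ to within $3\beta v$. It therefore determines the cost of any interval in a suffix of length at most $2u$ to within $12\beta u=\gamma\zeta u$.

**Choosing a cell.** The decoder maintains $r(j)$, the index of the first unknown coefficient of $x_j$, with $r(j)=\infty$ when all are known. It reads the last $D$ inputs directly and starts with $r(j)=0$ elsewhere.

While some $r(j)$ is finite, apply Lemma 8. Since $c$ is $\rho$-sparse, items 2 and 4 give
$$\sum_Jc(J)\le(\rho+\gamma)u,\qquad \sum_Jc(U_J)\le(\rho+3\gamma)u.$$
Define the score of $J$ as
$$\frac{R_0\,c(U_J)+(1-R_0)\,c(J)}{|J|}.$$
By item 3, some score is at most $(\rho+3\gamma)/(1-4\gamma)$. Since $|J|\ge\zeta u$, the advice estimates each score to within $\gamma$. Choose the cell $J$ with the least estimate. By (6), its true score is at most $1-R_0-\gamma$.

**Recovering coefficients.** Let $A\times B$ be the tile of $J$. Define $\xi\in V^A$ by letting $\xi_j$ be the coefficient of $z^{r(j)}$ in $x_j$ for $j\in M_J$, and $\xi_j=0$ otherwise.

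For $t\in J$, consider the coefficient of $\chi_t$ in degree $\min_je_t(j)$. An input $j\notin M_J$ contributes through a coefficient of index less than $r(j)$, which is known. Subtracting these contributions leaves $\sum_{j\in A}P_{t,j}\xi_j$.

The received word thus supplies a copy of $P^{(h)}\xi$ with cost at most $c(J)$. Its systematic part supplies a copy of $\xi$ with cost at most $c(U_J)$. Lemma 7 recovers $\xi$, and we advance $r(j)$ for each $j\in M_J$. After at most $\sum_jd_j=O(T\log(T+1))$ steps, all inputs are known.

**Removing the advice.** Try all the polynomially many advice strings, abandoning any run in which a block decoder fails. Output a candidate whose cost satisfies the hypothesis. The true message is such a candidate.

Suppose $x$ and $x'$ both qualify. By (1), the indicator of the positions where their encodings differ is $\rho$-sparse and zero at the last $D$ positions. Erase exactly these positions in the encoding of $x$. The resulting word has the same cost function, and hence the same advice, for $x$ and $x'$. The deterministic procedure above returns both, so $x=x'$. ∎

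**Proof of Theorem 3.** Use Proposition 9 with $k/n=R$, $\rho=\delta$ and $L=1$. Group every $D$ consecutive symbols into one.

Suppose the cost of the grouped word is $\delta$-sparse. The last group has integer cost at most $\delta<1$, so its cost is zero. Give each original symbol the cost of its group, which is an upper bound on its true cost. The sparsity inequalities for this function hold at group boundaries, and by linear interpolation they hold between them. So Proposition 9 applies. ∎

## 5. The inner code

### 5.1 Construction

Divide time into consecutive *packets* of lengths $\ell_0,\ell_1,\dots$, as in Proposition 9. In Sections 5 and 6, $\tau$ denotes a time and $t$ a packet index. Packet lengths vary slowly:
$$\sum_{t\in[a,N)}\Bigl(1-\frac{\ell_t}{\ell_N}\Bigr)\le\frac{2(N-a)}L.\tag{7}$$
The summand is nonincreasing in $t$, so it suffices to check $a=0$. That case follows from
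$$\sum_{t<N}\bigl(\lfloor\log(N+1)\rfloor-\lfloor\log(t+1)\rfloor\bigr)=\sum_{i=1}^{\lfloor\log(N+1)\rfloor}(2^i-1)\le2N.$$

The inner code reads $\nu$ streams $\sigma=(\sigma^1,\dots,\sigma^\nu)$, each with symbols in $\mathbb F_q^n$. We say $\sigma$ has *level at most $i$* if $\sigma^{i+1},\dots,\sigma^\nu$ vanish.

The *state* at a time $\tau$ in packet $t$ consists of all inputs from the start of packet $\max(0,t-D)$ through time $\tau$. It has $O(\log(\tau+2))$ field elements. Time $\tau$ is *busy* if its state is nonzero, and *idle* otherwise. The output $(G\sigma)_\tau\in\mathbb F_q^m$ is a matrix $G_\tau$ applied to the state.

Fix either metric on $\mathbb F_q^m$. Suppose we have rationals $\delta_i\in(0,1)$ and numbers $\Lambda_i>1$ such that every value $\Lambda_i^{\delta_i-\|y\|}$ is rational and, for uniform $Y\in\mathbb F_q^m$,
$$q^{in}\;\mathbb E\,\Lambda_i^{\delta_i-\|Y\|}\le\frac1{\nu+1}\qquad(1\le i\le\nu).\tag{8}$$

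**Lemma 10.** Under (8), the matrices $G_\tau$ can be computed in time polynomial in $\tau$ so that the following holds. Let $\sigma$ have level at most $i$. If $a=0$ or time $a-1$ is idle, then for all $b>a$,
$$\sum_{\tau\in[a,b)}\|(G\sigma)_\tau\|\ge\delta_i\cdot\#\{\text{busy times in }[a,b)\}.\tag{9}$$
If $a$ is the first time of a packet $t$, then (9) holds with $D\ell_t$ subtracted from the right side, with no assumption on time $a-1$.

*Proof.* Consider triples $(i,a,\sigma)$ in which $a<b$ and $\sigma$ is an input on $[0,b)$ that has level at most $i$, vanishes before $a$, and is busy throughout $[a,b)$. Define
$$\Phi_b=\sum_{(i,a,\sigma)}\ \prod_{\tau\in[a,b)}\Lambda_i^{\delta_i-\|(G\sigma)_\tau\|}.$$
We have $\Phi_0=0$, and we maintain $\Phi_b<1$.

A triple for $b+1$ extends either a triple for $b$ or one of the $\nu$ empty triples with $a=b$. At level $i$ there are at most $q^{in}$ extensions. The new state is nonzero, so a uniformly random $G_b$ maps it to a uniform output. By (8),
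$$\mathbb E\,\Phi_{b+1}\le\frac{\Phi_b+\nu}{\nu+1}<1.$$
Choose the first matrix $G_b$ for which $\Phi_{b+1}<1$.

There are polynomially many matrices and states. Grouping the triples by $i$ and by their current state computes $\Phi_{b+1}$ by dynamic programming, using rationals of $O(b+1)$ bits. So the choice takes polynomial time.

Every term of $\Phi_b$ is less than $1$. Hence every triple has total output weight greater than $\delta_i(b-a)$.

To prove (9), apply this to each maximal busy run in $[a,b)$. Such a run starts at time $0$ or just after an idle time, so zeroing the earlier inputs does not change its states.

For the last claim, let $a'$ begin packet $\max(0,t-D)$, and zero the inputs before $a'$. The states from time $a$ onward are unchanged. Apply (9) on $[a',b)$. The interval $[a',a)$ contributes weight at most $D\ell_t$. ∎

### 5.2 Generalized minimum distance decoding on a trellis

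A *trellis* is a layered directed graph with edges between consecutive layers. A *path* visits every layer. Let $d(\pi,\pi')$ be the number of layers in which two paths differ.

A *word* gives either a vertex or an erasure in each layer. Its cost relative to a path is the number of erasures plus twice the number of wrong vertices.

**Lemma 11.** Suppose a trellis has $s$ layers, at least one path, and nonnegative rational edge lengths. Suppose that for some $\beta\ge0$, the path lengths satisfy
$$f(\pi)+f(\pi')\ge d(\pi,\pi')-\beta\qquad\text{for all }\pi,\pi'.$$
For any fixed integer $Q\ge1$, one can compute in polynomial time $Q$ words such that, for every path $\pi$, one of them has cost at most $2f(\pi)+\beta+s/Q$ relative to $\pi$.

*Proof.* Let $\hat\pi$ be a shortest path, of length $\hat f$. For an interval $P$ of layers, a *detour on $P$* is a path that differs from $\hat\pi$ exactly on $P$. Let $\Delta(P)\ge0$ be the minimum of $f(\pi)-\hat f$ over these detours, or $\infty$ if there are none. Each $\Delta(P)$ is a shortest-path computation.

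Solve the linear program
$$\text{maximize }\sum_t\omega(t)\quad\text{subject to}\quad0\le\omega(t)\le1,\qquad \omega(P)\le\Delta(P)\ \text{ for all }P.$$
We claim that its optimum is at least $s-2\hat f-\beta$.

Interval incidence matrices are totally unimodular [Sch86]. By duality, the optimum therefore equals the minimum, over families $\mathcal P$ of intervals, of
$$\sum_{P\in\mathcal P}\Delta(P)+s-\Bigl|\bigcup\mathcal P\Bigr|.$$
Take a minimizing family with the fewest members, and an optimal detour on each member. No member is contained in the union of the others. List the members as $P_1,P_2,\dots$ from left to right. Then at least one layer separates $P_j$ from $P_{j+2}$.

The detours on $P_j$ and $P_{j+1}$ share no vertex in $P_j\cap P_{j+1}$. Otherwise, exchanging their tails at that vertex would give a detour on $P_j\cup P_{j+1}$ and another path, of length at least $\hat f$. Then $\Delta(P_j\cup P_{j+1})\le\Delta(P_j)+\Delta(P_{j+1})$, and merging the two intervals would contradict minimality.

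Combine the odd-numbered detours into one path and the even-numbered detours into another. These two paths differ on all of $\bigcup\mathcal P$. The hypothesis gives
$$2\hat f+\sum_{P\in\mathcal P}\Delta(P)\ge\Bigl|\bigcup\mathcal P\Bigr|-\beta,$$
which proves the claim.

For $j=1,\dots,Q$, let the $j$-th word keep the vertex of $\hat\pi$ where $\omega(t)\ge j/Q$, and erase it elsewhere. Let $X$ be the set of layers where a given path $\pi$ differs from $\hat\pi$. Splitting $X$ into maximal intervals splits $\pi$ into detours, whose excess lengths add. Hence $\omega(X)\le f(\pi)-\hat f$. The average cost of the $Q$ words is at most
$$\sum_t\bigl(1-\omega(t)\bigr)+\frac sQ+2\omega(X)\le2f(\pi)+\beta+\frac sQ.\qquad∎$$

## 6. Concatenation

**Proposition 12.** Assume (8). Let $0<k_i<n$ be integers with
$$\delta<\delta_i(1-k_i/n)\qquad(1\le i\le\nu).$$
There is an explicit linear tree code with input symbols in $\mathbb F_q^{k_1+\dots+k_\nu}$ and output symbols in $\mathbb F_q^m$ that is $\delta$-decodable in the metric used in (8).

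*Proof.* Choose rationals $\rho_i$ with $\delta/\delta_i<\rho_i<1-k_i/n$. Choose $L$ so that
$$\delta/\delta_i+2/L<\rho_i\qquad\text{for all }i.\tag{10}$$
Take the outer codes of Proposition 9 with parameters $(k_i,n,\rho_i)$ and common values of $D,L_0,L$.

**Encoding.** Split the message into streams $x^1,\dots,x^\nu$, where $x^i$ has $k_i$ field elements per step. The part of $x^i$ in packet $t$ is the $t$-th input of the $i$-th outer code. The corresponding check $\chi_t$ is known when the packet begins.

At each time in packet $t$, let $\sigma^i_\tau$ consist of the $k_i$ new message elements and the next $n-k_i$ elements of that check. Thus packet $t$ of $\sigma^i$ is the $t$-th outer output symbol. Output $G\sigma$. This map is linear, online and explicit.

Fix a prefix length $T$, and let $N$ be the index of the packet containing time $T-1$.

**Uniqueness.** We show that at most one message has $\delta$-sparse cost relative to a given received word. By (1), it suffices to rule out a message $x$ that is nonzero on $[0,T)$ and for which $\tau\mapsto\|(G\sigma)_\tau\|$ is $\delta$-sparse. Given such an $x$, let $i$ be the largest index with $x^i\ne0$ on $[0,T)$.

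The indicator of the busy times is $(\delta/\delta_i)$-sparse. For a suffix that starts at $0$ or just after an idle time, this follows from (9). Any other suffix extends backward to one of these by adding only busy times, which cannot lower its busy fraction.

Since $\delta/\delta_i<1$, time $T-1$ is idle. So $\sigma$ vanishes on the last $D$ packets before packet $N$, and on packet $N$ through time $T-1$.

For $t<N$, let $c'(t)$ be $1$ if packet $t$ of $\sigma^i$ is nonzero, and $0$ otherwise. If $c'(t)=1$, then $t+1<N$ and all of packet $t+1$ is busy. Counting busy times from the start of packet $a+1$ gives
$$\sum_{t\in[a,N)}c'(t)\ell_t\le\frac{\delta}{\delta_i}(N-a)\ell_N.$$
By (7) and (10), $c'$ is $\rho_i$-sparse. It is also zero at the last $D$ positions.

Erase the nonzero outer symbols. The decoder of Proposition 9 must return both $x^i$ and $0$ on the first $N$ packets. Since $x^i$ also vanishes on the rest of $[0,T)$, this is a contradiction.

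**Decoding.** We give a decoder that uses $O(\log T)$ bits of advice. By uniqueness, it then suffices to try all advice strings and test the cost of each candidate.

We recover $x^\nu,x^{\nu-1},\dots,x^1$ in this order. At stage $i$, subtract the contributions of the streams already recovered. What remains is a corrupted inner encoding of an input of level at most $i$, with the original $\delta$-sparse cost $c$.

We use a small constant $\gamma\in(0,1)$ and large constants $Q$ and $E\ge D$, chosen below. The advice supplies $\sigma^i$ on packets $N-E,\dots,N$, through time $T-1$. This takes $O(\log T)$ bits, and it completes the stage if $N\le E$.

Otherwise, partition the earlier packets into *segments*, working backward. When packets $[N-v,N)$ are covered, the next segment consists of the preceding $\lceil\gamma v\rceil$ packets, or all the remaining packets if there are fewer. There are $O(\log T)$ segments.

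*Decoding one segment.* For a segment $I=[a,b)$, form a trellis with layers $a,\dots,b$.

- A vertex in layer $t$ is an input of level at most $i$ on packets $t-D,\dots,t-1$, omitting negative indices.
- Edges join consistent vertices. An edge from layer $t$ to layer $t+1$ determines the inner output on packet $t$.
- The length of this edge is the total cost of the received packet relative to that output, divided by $2\delta_i\ell_N$.

The trellis has polynomial size. If two paths differ in a layer $t<b$, the difference of their inputs is busy throughout packet $t$. By (1) and the last part of Lemma 10, the hypothesis of Lemma 11 holds with
$$\beta_I=1+\frac D{\delta_i}+\sum_{t\in I}\Bigl(1-\frac{\ell_t}{\ell_N}\Bigr).$$

The advice names the word from Lemma 11 that is good for the true path. This takes $O(1)$ bits per segment. Read outer symbol $t$, or an erasure, from layer $t+1$ of this word. The resulting outer cost on $I$ is at most
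$$\frac{c(\text{times in the packets of }I)}{\delta_i\ell_N}+\beta_I+\frac{|I|+1}Q.\tag{11}$$

*Checking sparsity.* The outer cost is zero on the last $E$ packets of $[0,N)$. Consider a suffix of $[0,N)$ with $v>E$ packets. Extending it to a segment boundary gives $v'\le(1+\gamma)v$ packets. It meets at most $1+v/(\gamma E)\le2v/(\gamma E)$ segments. From the start of the extended suffix to $T$ there are at most $(v'+1)\ell_N$ times.

Sum (11) over these segments, and use (7) and the sparsity of $c$. The outer cost of the suffix, divided by $v$, is at most
$$(1+\gamma)\Bigl(\frac\delta{\delta_i}+\frac2L+\frac1Q\Bigr)+\frac1E+\frac{2(2+D/\delta_i)}{\gamma E}.$$
By (10), this is at most $\rho_i$ if we first take $\gamma$ and $1/Q$ small, and then take $E$ large.

Proposition 9 now recovers $x^i$ on the first $N$ packets, and the advice supplies the rest. There are constantly many stages, so the total advice is $O(\log T)$ bits. ∎

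**Proof of Theorem 1.** The integrand defining $R_q(\delta)$ is continuous, and it is positive except at the upper endpoint. Take a large integer $s$, and let $\nu$ be the largest integer with $\nu/s<1-H_q(\delta)$. By approximating the integral with a Riemann sum, we can choose rationals $\delta_i,R_i$ with
$$\delta<\delta_i<H_q^{-1}(1-i/s),\qquad0<R_i<1-\delta/\delta_i,\qquad\frac1s\sum_{i=1}^\nu R_i\ge R.$$
Let $n$ be a large common multiple of their denominators. Put
$$m=sn,\qquad k_i=R_in,\qquad\Lambda_i=\Bigl(\frac{(q-1)(1-\delta_i)}{\delta_i}\Bigr)^m>1.$$
In the $\mathbb F_q$-metric, the values $\Lambda_i^{\delta_i-\|y\|}$ are rational. Independence of the coordinates gives
$$q^{in}\;\mathbb E\,\Lambda_i^{\delta_i-\|Y\|}=q^{-m(1-H_q(\delta_i)-i/s)}.$$
This tends to $0$ as $n$ grows, so (8) holds for large $n$. Proposition 12 gives a code of rate $\sum_ik_i/m\ge R$. ∎

As $q\to\infty$, we have $H_q^{-1}(y)\to y$. Hence $R_q(\delta)\to1-\delta-\delta\ln(1/\delta)$, as stated in the introduction.

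**Proof of Theorem 2.** Use the symbol metric, with
$$q=2,\qquad\nu=k_1=1,\qquad\delta_1=1-\frac{n+2}m,\qquad\Lambda_1=2^m.$$
The values $\Lambda_1^{\delta_1-\|y\|}$ are integer powers of two, and
$$2^n\,\mathbb E\,\Lambda_1^{\delta_1-\|Y\|}\le2^n\bigl(2^{-m}2^{m\delta_1}+2^{m(\delta_1-1)}\bigr)=\tfrac12.$$
So (8) holds, and Proposition 12 applies. ∎

## 7. Interactive coding

We now prove Theorem 4. Pointers to earlier messages come from [BR14], and the counting of good rounds follows [FGOS15, BE17]. Resending the history with a block code is similar to [GH14].

There are $N$ rounds, numbered $1,\dots,N$, and each party sends one symbol per round. Put $\theta=1/2-\varepsilon$. Let $e(t)\in\{0,1,2\}$ count the corruptions in round $t$, so that $e([1,N])\le(\theta-\varepsilon)N$. Put $F=\lceil8/\varepsilon\rceil$ and $N=Fn$.

**Messages.** A party's messages define a *pointer* and a binary *label* for each of its rounds. Round $0$ has the empty label and no pointer. A *move* from round $s$ either goes back between $1$ and $F$ rounds, or follows the pointer of $s$ if it is already defined.

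The message in round $t$ specifies one to three moves starting from $t$, and possibly one bit. The pointer of $t$ is the endpoint of these moves. The label of $t$ is the label of that endpoint, followed by the bit if there is one.

The message alphabet has constant size. Each party encodes its messages with a $2\theta$-decodable code from Theorem 1, with $q$ sufficiently large.

**Strategy.** Call a string of length at most $n$ *consistent* for a party if each of that party's bits in it is the one its next-bit function prescribes. The strings consistent for both parties are exactly the prefixes of the true transcript. In each round, a party does the following.

1. Decode the other party's earlier messages and compute their labels. If decoding fails or gives malformed messages, use only the empty label.
2. Take a longest such label that is consistent for itself. If it has length less than $n$ and the party speaks next, append the party's next bit. Call the result the *goal*.
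3. Find the longest of its own labels that is a prefix of the goal. The earliest round with this label is the *target*.
4. Send the first three moves of a shortest route to the target, or the whole route if it is shorter. If the target is reached and the goal is longer than its label, also send the next bit of the goal.

By induction, a party's own labels are always consistent for it.

**Good rounds.** Call round $t$ *good* if $e([a,t))\le\theta(t-a)$ for all $1\le a<t$. In a good round, both parties decode correctly.

At most $e([1,\tau])/\theta$ of the first $\tau$ rounds are bad. To see this, take the last bad round $t\le\tau$ and a violating interval $[a,t)$. Charge rounds $a+1,\dots,t$ to the errors in that interval, and repeat on rounds $1,\dots,a$.

**Progress.** A party's *progress* is the length of its longest label that is a prefix of the true transcript. The simulation is *finished* when both parties have progress $n$.

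In a good round that starts unfinished, call the party with smaller progress *active*. In a tie, the active party is the one who speaks next. The active party's goal is a true prefix longer than its progress. Its target is the round $s$ in which it reached its current progress.

Fix a party and a value of its progress. Let $t_1<\dots<t_p$ be the good rounds in which it is active at that value. Let $\lambda_i$ be the number of moves needed to go from $t_i$ to $s$ at the start of round $t_i$. Then $\lambda_1\le\lceil(t_1-s)/F\rceil$. For $i<p$, the target is not reached, so the new pointer replaces three moves by one. Thus
$$\lambda_{i+1}\le\lceil(t_{i+1}-t_i)/F\rceil+\lambda_i-2.$$
Since $\lambda_p\ge1$, summing gives $p\le(t_p-s)/F+1$.

For each party, the intervals $(s,t_p]$ for different progress values are disjoint. So at most $2(N/F+n)\le\varepsilon N/2$ good rounds start unfinished. Consequently, if the simulation is unfinished after round $\tau$, then
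$$e([1,\tau])\ge\theta\tau-\varepsilon N/4.\tag{12}$$

**Output.** Call the multiples of $N/F$ *checkpoints*. For each checkpoint $0<\tau<N$, each party also sends a block encoding of its first $\tau$ messages during rounds $(\tau,N]$, on a separate track. We use a code that corrects a $\theta$ fraction of errors in polynomial time. Since $N-\tau\ge N/F$, standard concatenated codes [For66] do this over a constant alphabet. There are fewer than $F$ tracks, so the overall alphabet remains constant.

At the end, each party decodes these tracks in increasing order of $\tau$. It outputs the first length-$n$ label it finds that is consistent for itself.

Suppose the simulation is unfinished at the checkpoint preceding a checkpoint $\tau$. By (12), $e([1,\tau])\ge\theta\tau-\varepsilon N/2$. Therefore
$$e((\tau,N])\le\theta(N-\tau)-\varepsilon N/2.$$
This forces $\tau<N$, and it shows that track $\tau$ is decoded correctly.

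So the simulation finishes by some checkpoint before $N$, and all tracks up to the first such checkpoint are decoded correctly. Each party finds a suitable label by then. That label is consistent for both parties, so it is the true transcript. ∎
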